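# Boundary concentration of holomorphic functions and the Marshall–Smith problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that if $f$ is holomorphic in the unit disc and $f(0)=0$, then the preimage of any sector of half-angle $\varepsilon$ carries at least the fraction $c\varepsilon^2$ of $\int|f|\,dA$. The order $\varepsilon^2$ is optimal. This answers a question of Marshall and Smith [12], who obtained a positive fraction for univalent $f$. For every standard weighted Bergman space we determine exactly which sectors admit such an estimate. We deduce that generalized Young measures generated by holomorphic functions on a $C^1$ domain charge every arc of directions at the boundary. As an application, an extremal quasiconformal dilatation which omits a sector is of Teichmüller type.

## 1. Introduction

A bounded sequence in $L^1$ can concentrate its mass on a null set. The generalized Young measures of DiPerna and Majda [4] and of Alibert and Bouchitté [1] record where this happens and in which directions the large values point. Differential constraints restrict these directions. When no mass reaches the boundary of the domain, the restrictions are known for gradients [10] and for operators of constant rank [2, 9].

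Baía, Krömer and Kružík [3] treated gradients up to the boundary. Their idea is to detach the part which concentrates at the boundary and to study it separately. It is governed by the positively one-homogeneous integrands, possibly of changing sign, whose integrals over admissible fields are nonnegative. They call these integrands quasi-sublinear from below. Here we study an integrand of this kind for the Cauchy–Riemann equations, for which concentration occurs only at the boundary; see [8] for the difficulties that such constraints cause there.

Let $\Sigma_\varepsilon:=\{w\neq0:\ |\arg w|<\varepsilon\}$. The integrand of interest is $|w|(\chi_{\Sigma_\varepsilon}(w)-\delta)$. The question is whether for each $\varepsilon>0$ there is $\delta>0$ such that
$$
\int_{f^{-1}(\Sigma_\varepsilon)}|f|\,dA\ \ge\ \delta\int_{\mathbb D}|f|\,dA\qquad\text{for all integrable holomorphic $f$ with } f(0)=0. \tag{1.1}
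$$
It originates in the theory of extremal quasiconformal mappings. Ortel and Smith [13] dealt with wide sectors, whose half-angle may be slightly below $\pi/2$. Marshall and Smith [12] proved (1.1) for every $\varepsilon$ when $f$ is *univalent*, and left open whether this hypothesis is needed.

Pérez-González and Ramos Fernández studied the weighted spaces $A^p_\alpha$, again for univalent functions. They obtained the estimate for all sectors if $p=1$ and $\alpha\ge0$ [16], or if $p\ge1$ and $\alpha>2p-1$ [14]. They also showed that it fails for narrow sectors if $\alpha<2p-2$. To our knowledge, (1.1) for general $f$ and small $\varepsilon$ has remained open.

A simple example shows that the problem is a borderline one. For small $\varepsilon$, the function
$$
u(z):=-(1-z)^{-\beta},\qquad \beta:=2-2\varepsilon/\pi,
$$
omits $\Sigma_\varepsilon$, satisfies $|u(0)|=1$, and has $L^1$ norm of order $1/\varepsilon$. As $\varepsilon\to0$, the functions $u/\|u\|_{L^1}$ concentrate at $z=1$, while the omitted sector closes up. We must show that no holomorphic sequence can concentrate while nearly avoiding a *fixed* sector. Convexity does not help, since for $\varepsilon<\pi/2$ our integrand has no convex minorant. Moreover, such sequences do exist at a convex corner (Example 14).

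Our main goal is to prove (1.1), with the optimal order of $\delta$, and to settle its analogue for all $p>0$ and $\alpha>-1$. We split the integral, quantitatively and for a single function. We construct a slowly varying function $M$ whose norm is controlled by the mass of $f$ in the sector. Where $|f|\le CM$, nothing remains to be done. The rest of the disc is the concentrating part. There $f$ omits a sector on hyperbolic discs of fixed size, and its mass density is dominated by the divergence of an explicit vector field. Splittings of the disc which depend on the function also occur in Luecking's work on dominating sets [11].

Section 2 collects notation and tools, and Section 3 states the main result. Section 4 contains the splitting. Necessity and sufficiency of the condition on the angle are proved in Sections 5 and 6. We apply the result to generalized Young measures in Section 7 and to extremal dilatations in Section 8. The Appendix proves an auxiliary mean value inequality.

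## 2. Notations and preliminaries

### 2.1. Notation

- $\mathbb D$ is the unit disc, $\mathbb T$ its boundary, $dA$ the Lebesgue measure, and $\omega(z):=1-|z|^2$. The length of an arc $I\subset\mathbb T$ is $|I|$.
- $B(z,r)$ is an open Euclidean disc, and $B_z:=B\big(z,\frac{1-|z|}2\big)$ for $z\in\mathbb D$.
- $x_+:=\max\{x,0\}$.
- The numbers $p>0$ and $\alpha>-1$ are fixed, and $m:=\alpha+2>1$.
- $A^p_\alpha$ consists of the holomorphic $f$ on $\mathbb D$ with $\int_{\mathbb D}|f|^p\omega^\alpha\,dA<\infty$, and $A^1(\Omega)$ of the integrable holomorphic functions on $\Omega$.
- $c$ and $C$ are positive constants which depend only on $p$ and $\alpha$. Unless they carry an index, they may differ at each occurrence.

### 2.2. The hyperbolic distance

Let $d$ be the distance on $\mathbb D$ induced by $|dz|/\omega(z)$, so that $d(0,z)=\operatorname{artanh}|z|$. The term "$L$-Lipschitz" always refers to $d$. Thus $u$ is $L$-Lipschitz if and only if it is locally Lipschitz and $\omega|\nabla u|\le L$ a.e. For example, $\log\omega$ is $2$-Lipschitz.

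We have $d(z,\xi)\le1$ for $\xi\in B_z$. By Möbius invariance of $d$ and of $\omega^{-2}dA$,
$$
\int_{\mathbb D}e^{-3d(z,\xi)}\,\frac{dA(z)}{\omega(z)^2}=\int_{\mathbb D}\Big(\frac{1-|z|}{1+|z|}\Big)^{3/2}\frac{dA(z)}{\omega(z)^2}<\infty\qquad\text{for all }\xi\in\mathbb D. \tag{2.1}
$$

### 2.3. Harmonic and subharmonic functions

If $u$ is positive and harmonic in $B_z$, Harnack's inequality gives
$$
|\nabla u(z)|\le \frac{4u(z)}{1-|z|}. \tag{2.2}
$$

We also need the mean value inequality for small powers, which goes back to Hardy and Littlewood and to Fefferman and Stein [6]. The dependence on the exponent matters here. It follows from an argument of Domar [5], given in Appendix A.

**Lemma 1.** *Let $u\ge0$ be continuous and subharmonic in a neighbourhood of $\overline{B(\zeta,\rho)}$, and let $0<q\le2p$. Then*
$$
u(\zeta)^q\le\frac{C}{q\rho^2}\int_{B(\zeta,\rho)}u^q\,dA .
$$

### 2.4. Generalized Young measures

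Let $\Omega\subset\mathbb C$ be a bounded domain of class $C^1$. By [1], every bounded sequence in $L^1(\Omega;\mathbb C)$ has a subsequence $(f_n)$ which *generates* a triple $(\nu,\lambda,\nu^\infty)$, in the sense that
$$
\lim_{n\to\infty}\int_\Omega g\,v(f_n)\,dA=\int_\Omega g(z)\langle\nu_z,v\rangle\,dA(z)+\int_{\overline\Omega}g(x)\langle\nu_x^\infty,v^\infty\rangle\,d\lambda(x). \tag{2.3}
$$
Here $\lambda\ge0$ is a finite measure on $\overline\Omega$, while $\nu_z$ and $\nu^\infty_x$ are probability measures on $\mathbb C$ and $\mathbb T$, respectively. The identity holds for all $g\in C(\overline\Omega)$ and all continuous $v$ such that $v(w)=v^\infty(w)+o(|w|)$ at infinity, with $v^\infty$ continuous and positively one-homogeneous.

## 3. The main result

For $0<\varepsilon\le\pi$, define
$$
\delta_{p,\alpha}(\varepsilon):=\inf\left\{\frac{\int_{f^{-1}(\Sigma_\varepsilon)}|f|^p\omega^\alpha\,dA}{\int_{\mathbb D}|f|^p\omega^\alpha\,dA}\ :\ f\in A^p_\alpha,\ f(0)=0,\ f\not\equiv0\right\}.
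$$
The following theorem solves the problem of Marshall and Smith.

**Theorem 2.** *There are absolute constants $c,C>0$ such that, for every holomorphic $f$ on $\mathbb D$ and every $0<\varepsilon\le\pi$,*
$$
\int_{\mathbb D}|f|\,dA\le\frac C{\varepsilon^2}\int_{f^{-1}(\Sigma_\varepsilon)}|f|\,dA+\frac C\varepsilon|f(0)|.
$$
*Moreover, $c\varepsilon^2\le\delta_{1,0}(\varepsilon)\le C\varepsilon^2$.*

It is the case $p=1$, $\alpha=0$ of a more general statement. Put
$$
\varepsilon_*:=\pi\Big(1-\frac{\alpha+2}{2p}\Big)<\pi .
$$
For $(\varepsilon_*)_+<\varepsilon\le\pi$, let
$$
\eta:=\varepsilon-\varepsilon_*,\qquad \Gamma:=\eta^{1+\alpha_+},\qquad \tau:=\frac{\varepsilon-(\varepsilon_*)_+}{\varepsilon}. \tag{3.1}
$$
Note that $\eta,\Gamma\le C$, that $0<\tau\le1$, and that $\tau=1$ if $\varepsilon_*\le0$.

**Theorem 3** (characterization of the admissible sectors). *Let $p>0$, $\alpha>-1$ and $0<\varepsilon\le\pi$.*

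*(i) $\delta_{p,\alpha}(\varepsilon)>0$ if and only if $\varepsilon>\varepsilon_*$.*

*(ii) If $\varepsilon>\varepsilon_*$, then every holomorphic $f$ on $\mathbb D$ satisfies*
$$
\int_{\mathbb D}|f|^p\omega^\alpha\,dA\le\frac C\Gamma\Big(|f(0)|^p+\frac1{\varepsilon\,\tau^{2p}}\int_{f^{-1}(\Sigma_\varepsilon)}|f|^p\omega^\alpha\,dA\Big). \tag{3.2}
$$

*(iii) If $\alpha>2p-2$, then $c\varepsilon\le\delta_{p,\alpha}(\varepsilon)\le\varepsilon/\pi$.*

*(iv) If $\alpha=2p-2$, then $c\varepsilon^{2+\alpha_+}\le\delta_{p,\alpha}(\varepsilon)\le C\varepsilon^2$.*

**Remark 4.** All sectors are admissible exactly when $\alpha\ge2p-2$. No integrability is assumed in (ii), so $f\in A^p_\alpha$ as soon as the integral over the preimage of one admissible sector is finite. The bounds in (iv) match for $\alpha\le0$. We do not determine the exact order in (iv) for $\alpha>0$.

The upper bounds for $\delta_{p,\alpha}$ are proved in Section 5. Inequality (3.2) combines Proposition 6, which constructs the function $M$, with Proposition 9, which estimates $f$ in terms of $M$.

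## 4. Separating the concentrating part

In this section and in Section 6, we assume $(\varepsilon_*)_+<\varepsilon\le\pi$ and use (3.1). For $f$ holomorphic on $\mathbb D$, we put
$$
\varepsilon_1:=\frac{\varepsilon+(\varepsilon_*)_+}2,\qquad K:=\frac{2m+4}p,\qquad E_f:=\{0\}\cup f^{-1}\big(\overline{\Sigma_{\varepsilon_1}}\big).
$$
The set $E_f$ is closed in $\mathbb D$ and contains the zeros of $f$.

**Definition 5.** A *barrier* for $f$ is a function $M:\mathbb D\to(0,\infty)$ such that $\log M$ is $K$-Lipschitz and $|f|\le M$ on $E_f$.

We include an extra weight $W$ in the estimates. It will be used for localization in Section 7.

**Proposition 6.** *Let $f\not\equiv0$ be holomorphic on $\mathbb D$, let $W>0$ be such that $\log W$ is $1$-Lipschitz, and suppose that*
$$
S:=\int_{f^{-1}(\Sigma_\varepsilon)}|f|^pW\omega^\alpha\,dA<\infty .
$$
*Then $f$ has a barrier $M$ with*
$$
\int_{\mathbb D}M^pW\omega^\alpha\,dA\le C\Big(W(0)|f(0)|^p+\frac S{\varepsilon\,\tau^{2p}}\Big). \tag{4.1}
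$$

**Proof.** Let $\gamma:=\pi/(2\varepsilon)$ and $q:=p/\gamma=2p\varepsilon/\pi\le2p$. Define $v(w):=|w|^\gamma\cos(\gamma\arg w)$ on $\Sigma_\varepsilon$ and $v:=0$ elsewhere. The function $v\circ f$ is continuous, nonnegative, and harmonic where it is positive. Hence it is subharmonic.

We have $v(w)^q\le|w|^p\chi_{\Sigma_\varepsilon}(w)$. Since $\cos(\gamma\varepsilon_1)=\sin(\pi\tau/4)\ge\tau/2$, we also have $|w|^p\le(2/\tau)^{2p}v(w)^q$ on $\overline{\Sigma_{\varepsilon_1}}$. Lemma 1, applied on $B_\zeta$, therefore gives
$$
|f(\zeta)|^p\le\frac C{\varepsilon\,\tau^{2p}}\int_{B_\zeta\cap f^{-1}(\Sigma_\varepsilon)}|f|^p\,\frac{dA}{\omega^2}\qquad\text{whenever }f(\zeta)\in\overline{\Sigma_{\varepsilon_1}}. \tag{4.2}
$$

Define
$$
M(z):=\sup_{\zeta\in E_f}|f(\zeta)|\,e^{-Kd(z,\zeta)}\in[0,\infty].
$$
By (4.2), and since $d(\zeta,\xi)\le1$ for $\xi\in B_\zeta$,
$$
M(z)^p\le|f(0)|^pe^{-pKd(z,0)}+\frac C{\varepsilon\,\tau^{2p}}\int_{f^{-1}(\Sigma_\varepsilon)}|f(\xi)|^pe^{-pKd(z,\xi)}\,\frac{dA(\xi)}{\omega(\xi)^2}. \tag{4.3}
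$$
The function $\log(W\omega^m)$ is $(2m+1)$-Lipschitz, and $pK-(2m+1)=3$. Thus (2.1) yields
$$
\int_{\mathbb D}e^{-pKd(z,\xi)}W(z)\omega(z)^\alpha\,dA(z)\le CW(\xi)\omega(\xi)^m.
$$
Integrating (4.3) against $W\omega^\alpha\,dA$, we obtain (4.1).

By definition, $|f|\le M$ on $E_f$, and $M(z)\le e^{Kd(z,z')}M(z')$ for all $z,z'$. In view of (4.1), $M$ is therefore finite everywhere. It is either positive everywhere or identically zero. In the latter case $f(0)=0$ and $f$ omits $\Sigma_{\varepsilon_1}$, so $f\equiv0$ by the open mapping theorem. This was excluded, and $M$ is a barrier. ∎

The next lemma gives the distortion estimate which replaces univalence.

**Lemma 7.** *There is $C_1=C_1(p,\alpha)$ with the following property. If $M$ is a barrier for $f$, then $N:=\log(1+|f|/M)$ is $C_1$-Lipschitz. Moreover, with $L:=C_1+\log2$, every point $z$ of the open set*
$$
G:=\{N>L\}
$$
*satisfies $|z|>\frac12$ and $B_z\cap E_f=\emptyset$.*

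**Proof.** Fix $z\in\mathbb D$ and put $R:=e^KM(z)$. On $B_z$ we have $M\le R$, so $f$ takes no value in $[2R,\infty)$ there. Hence $\pi+\arg(2R-f)$ is harmonic in $B_z$, with values in $(0,2\pi)$. By (2.2),
$$
\frac{|f'(z)|}{|2R-f(z)|}\le\frac{8\pi}{1-|z|}.
$$
Thus $\omega|f'|\le C(|f|+M)$ on $\mathbb D$. Since $\omega|\nabla M|\le KM$ a.e. and $N=\log(|f|+M)-\log M$, the first assertion follows.

On $E_f$ we have $N\le\log2$. Therefore $d(z,\zeta)>1$ for all $z\in G$ and $\zeta\in E_f$. This gives $B_z\cap E_f=\emptyset$. Taking $\zeta=0$, we get $|z|>\tanh1>\frac12$. ∎

## 5. Necessary conditions on the angle

The restrictions come from functions which concentrate at one boundary point. For related counterexamples, see [14, 16].

**Proposition 8.** *Let $0<\varepsilon\le\pi$.*

*(a) $\delta_{p,\alpha}(\varepsilon)\le\varepsilon/\pi$.*

*(b) If $\varepsilon\le\varepsilon_*$, then $\delta_{p,\alpha}(\varepsilon)=0$.*

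*(c) If $\varepsilon_*=0$, then $\delta_{p,\alpha}(\varepsilon)\le C\varepsilon^2$.*

**Proof.** For (a), take $f(z)=z$.

In (b) and (c) we have $\beta_*:=m/p\le2$. Consider
$$
f_\beta(z):=1-(1-z)^{-\beta},\qquad \beta_*/2\le\beta<\beta_*.
$$
Write $1-z=\rho e^{i\vartheta}$, where $|\vartheta|<\pi/2$ and $0<\rho<2\cos\vartheta$. Then $\omega=\rho(2\cos\vartheta-\rho)$. Since $\alpha>-1$, the integral $\int(2\cos\vartheta-\rho)^\alpha d\vartheta$ over the admissible $\vartheta$ is bounded for $\rho\le\frac12$. Hence $f_\beta\in A^p_\alpha$, and clearly $f_\beta(0)=0$.

For $\rho\le\frac12$ and $|\vartheta|\le\pi/3$, we have $\rho/2\le\omega\le2\rho$ and $|f_\beta|\ge c\rho^{-\beta}$. Therefore
$$
\int_{\mathbb D}|f_\beta|^p\omega^\alpha\,dA\ge c\int_0^{1/2}\rho^{m-\beta p-1}d\rho\ge\frac c{m-\beta p}. \tag{5.1}
$$

(b) By monotonicity we may take $\varepsilon=\varepsilon_*=\pi-\pi\beta_*/2$. Let $\rho\le\rho_0$, where $\rho_0=\rho_0(p,\alpha)$ is small. From $f_\beta=-(1-z)^{-\beta}\big(1-(1-z)^\beta\big)$ we get
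$$
|\arg f_\beta|\ge\pi-\beta_*|\vartheta|-C\rho^\beta .
$$
Thus $f_\beta(z)\in\Sigma_{\varepsilon_*}$ forces $\pi/2-|\vartheta|\le C\rho^\beta$. The integral of $(2\cos\vartheta-\rho)^\alpha$ over these $\vartheta$ is at most $C\rho^{\beta(\alpha+1)}$. Since $|f_\beta|\le C$ for $\rho\ge\rho_0$, we obtain
$$
\int_{f_\beta^{-1}(\Sigma_{\varepsilon_*})}|f_\beta|^p\omega^\alpha\,dA\le C+C\int_0^{\rho_0}\rho^{m-\beta p-1+\beta(\alpha+1)}d\rho\le C .
$$
Letting $\beta\uparrow\beta_*$ in (5.1) proves (b).

(c) By (a) we may assume $\varepsilon\le\pi/4$. Let $\beta:=2-4\varepsilon/\pi\in[1,2)$. We claim that
$$
f_\beta(z)\in\Sigma_\varepsilon\quad\Longrightarrow\quad|f_\beta(z)|\le C|z|\ \text{ and }\ |\operatorname{Im}z|\le C\varepsilon|z|. \tag{5.2}
$$

Suppose that $w:=f_\beta(z)\in\Sigma_\varepsilon$. We have $|\arg(w-1)|=\pi-\beta|\vartheta|>2\varepsilon$. If $w$ is real, this gives $0<w<1$. Otherwise, the triangle with vertices $0,1,w$ has an angle smaller than $\varepsilon$ at $0$ and an angle larger than $\varepsilon$ at $w$. In both cases, $\rho^{-\beta}=|w-1|<1$.

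It follows that $|w|<2$, $1<\rho<2$ and $|\vartheta|<\pi/3$. Since $f_\beta(0)=0$ and $|f_\beta'|\le16$ on $B(0,\frac12)$, we get $|w|\le C|z|$. Finally, $|\vartheta|\le|\beta\vartheta|\le2\pi/3$, and so
$$
|\operatorname{Im}z|\le2|\vartheta|\le C\rho^{-\beta}|\sin\beta\vartheta|=C|\operatorname{Im}w|\le C\varepsilon|z|.
$$
This proves (5.2).

By (5.2), $f_\beta$ is bounded by $C$ on $f_\beta^{-1}(\Sigma_\varepsilon)$, and this set meets each circle $|z|=r$ in angular measure at most $C\varepsilon$. The integral of $|f_\beta|^p\omega^\alpha$ over it is therefore at most $C\varepsilon$. By (5.1), the integral over $\mathbb D$ is at least $c/\varepsilon$. ∎

## 6. Sufficient conditions on the angle

We now show that a barrier, which bounds $f$ pointwise only on $E_f$, controls its entire norm.

**Proposition 9.** *There is $c_0=c_0(p,\alpha)>0$, with $c_0\Gamma\le1$, such that the following holds. Let $M$ be a barrier for $f$, let $\log W$ be $c_0\Gamma$-Lipschitz, and assume $\int_{\mathbb D}|f|^pW\omega^\alpha\,dA<\infty$. Then*
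$$
\int_{\mathbb D}|f|^pW\omega^\alpha\,dA\le\frac C\Gamma\int_{\mathbb D}M^pW\omega^\alpha\,dA .
$$

Let $N$, $L$ and $G$ be as in Lemma 7. On $G$ we use the harmonic function $y:=\log(1/|z|)$. Since $|z|>\frac12$ there,
$$
1-|z|\le y\le2(1-|z|),\qquad 1\le|\nabla y|\le2. \tag{6.1}
$$
The proof rests on the next lemma. Its construction combines a comparison function of Phragmén–Lindelöf type with the ground state substitution familiar from Hardy inequalities.

**Lemma 10.** *Let $P:=|f|^py^\alpha$. There is a smooth vector field $Z$ on $G$ such that*
$$
\operatorname{div}Z\ge\frac{\alpha+1}2P\qquad\text{and}\qquad|Z|\le\frac C\Gamma\,yP .
$$

**Proof.** *Step 1: estimates for the argument.* Put
$$
\ell_*:=\pi-\varepsilon_*,\qquad \ell:=\ell_*-\frac\eta4,\qquad b:=\frac\pi{2\ell_*}=\frac pm,\qquad b_1:=\frac\pi{2\ell},\qquad\kappa:=b_1^2-b^2 .
$$
Since $0<\eta\le\ell_*$, we have $\frac34\ell_*\le\ell<\ell_*$. Consequently $b<b_1\le\frac43b$ and $\kappa\ge c\eta$.

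On $\mathbb D\setminus E_f$, write $\log(-f)=t+i\theta$ with the principal branch. The functions $t$ and $\theta$ are harmonic, $|\nabla t|=|\nabla\theta|$, and $\nabla t\cdot\nabla\theta=0$. Since $\varepsilon_1\ge\varepsilon_*+\eta/2$,
$$
|\theta|<\pi-\varepsilon_1\le\ell-\eta/4 .
$$
Hence $s:=\cos(b_1\theta)=\sin\big(b_1(\ell-|\theta|)\big)$ satisfies
$$
1\ge s\ge\frac{\ell-|\theta|}\ell\ge c\eta. \tag{6.2}
$$

For $z\in G$, both $\ell+\theta$ and $\ell-\theta$ are positive and harmonic in $B_z$, by Lemma 7. From (2.2), (6.1) and (6.2) we obtain
$$
a:=y|\nabla\theta|\le8(\ell-|\theta|)\le8\ell_*s\qquad\text{on }G. \tag{6.3}
$$

*Step 2: a field which controls $a$.* Let $H:=e^{-bt}s$ and $V:=y/H$. Since $t+i\theta$ is holomorphic, $\Delta H=-\kappa|\nabla\theta|^2H$. Together with $\Delta y=0$, this gives
$$
\operatorname{div}(H^2\nabla V)=\operatorname{div}(H\nabla y-y\nabla H)=\kappa|\nabla\theta|^2H^2V .
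$$
As $s^2=e^{2bt}H^2$, it follows that
$$
\operatorname{div}(s^2\nabla V)=2b\,s^2\,\nabla t\cdot\nabla V+\kappa|\nabla\theta|^2s^2V .
$$
Moreover, $\operatorname{div}(s^2\nabla t)=0$, because $t$ is harmonic and $s$ is a function of $\theta$. Define
$$
X:=s^2V^{m-1}\nabla V-\frac{2b}m\,s^2V^m\nabla t .
$$
In its divergence the terms containing $\nabla t\cdot\nabla V$ cancel, leaving
$$
\operatorname{div}X=(m-1)s^2V^{m-2}|\nabla V|^2+\kappa|\nabla\theta|^2s^2V^m .
$$
Since $bm=p$, we have $s^2V^m=s^{-\alpha}y^2P$. As $m>1$, we conclude that
$$
\operatorname{div}X\ge\kappa\,s^{-\alpha}a^2P. \tag{6.4}
$$

By (6.1) and (6.3), we have $|\nabla t|\le C/y$ and
$$
\frac{|\nabla V|}V\le\frac{|\nabla y|}y+b|\nabla t|+\frac{b_1|\nabla\theta|}s\le\frac Cy .
$$
Using also (6.2), we find
$$
|X|\le Cs^{-\alpha}yP\le C\eta^{-\alpha_+}yP. \tag{6.5}
$$

*Step 3: a field for small values of $a$.* Let $X_0:=yP\,\nabla y=e^{pt}y^{\alpha+1}\nabla y$. By (6.1), $|X_0|\le2yP$ and
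$$
\operatorname{div}X_0=(\alpha+1)P|\nabla y|^2+p\,yP\,\nabla t\cdot\nabla y\ge(\alpha+1-2pa)P. \tag{6.6}
$$
There is $C_2=C_2(p,\alpha)$ such that
$$
2pa\le\frac{\alpha+1}2+C_2\,s^{-\alpha}a^2. \tag{6.7}
$$
Indeed, this is obvious if $a\le a_0:=(\alpha+1)/(4p)$. If $a>a_0$, then (6.3) gives $a_0/(8\ell_*)\le s\le1$. Hence $s^{-\alpha}\ge c$, and (6.7) follows from $a\le a^2/a_0$.

Set $Z:=X_0+C_2\kappa^{-1}X$. The bound on $\operatorname{div}Z$ follows from (6.4), (6.6) and (6.7). The bound on $|Z|$ follows from (6.5), $\kappa\ge c\eta$ and $\Gamma\le C$. ∎

**Proof of Proposition 9.** Let $d\sigma:=|f|^pW\omega^\alpha\,dA$, which is a finite measure, and let $F:=\{N\le L+2\}$. For $R>1$, define
$$
\varphi:=\min\{1,(N-L-1)_+\},\qquad\chi_R:=\min\{1,(R-d(0,\cdot))_+\}.
$$
The function $\varphi\chi_RW$ is nonnegative, locally Lipschitz, and compactly supported in $G$. By Lemma 10,
$$
\frac{\alpha+1}2\int_G\varphi\chi_RWP\,dA\le-\int_GZ\cdot\nabla(\varphi\chi_RW)\,dA\le\frac C\Gamma\int_GP\,y\,|\nabla(\varphi\chi_RW)|\,dA .
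$$

On $G$, the functions $y$ and $\omega$ are comparable. Almost everywhere, we have $\omega|\nabla\varphi|\le C_1$, $\omega|\nabla\chi_R|\le1$ and $\omega|\nabla W|\le c_0\Gamma W$. Moreover, $\nabla\varphi=0$ outside $F$, and $\nabla\chi_R=0$ where $d(0,\cdot)<R-1$. Hence
$$
\int\varphi\chi_R\,d\sigma\le\frac{C_3}\Gamma\Big(\sigma(F)+\sigma\big(\{d(0,\cdot)\ge R-1\}\big)\Big)+C_3c_0\int\varphi\chi_R\,d\sigma ,
$$
where $C_3=C_3(p,\alpha)$ does not depend on $c_0$.

Choose $c_0\le1/(2C_3)$ so small that also $c_0\Gamma\le1$ for all admissible $\varepsilon$. We absorb the last term and let $R\to\infty$. Since $\sigma$ is finite, this gives $\int\varphi\,d\sigma\le2C_3\Gamma^{-1}\sigma(F)$. As $\varphi=1$ outside $F$, we get $\sigma(\mathbb D)\le C\Gamma^{-1}\sigma(F)$. Finally, $|f|\le e^{L+2}M$ on $F$. ∎

**Proof of Theorem 3.** We start with (ii). We may assume that $f\not\equiv0$ and that the right-hand side of (3.2) is finite. Let $M$ be the barrier from Proposition 6 with $W=1$.

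For $\frac12<r<1$, put $f_r(z):=f(rz)$ and $M_r(z):=M(rz)$. The map $z\mapsto rz$ does not increase $d$, so $M_r$ is a barrier for the bounded function $f_r$. We claim that
$$
\int_{\mathbb D}M_r^p\,\omega^\alpha\,dA\le C\int_{\mathbb D}M^p\omega^\alpha\,dA. \tag{6.8}
$$
For $|z|\le r$ we have $d(z,rz)\le(1-r)/(1-|z|)\le1$, whence $M_r(z)\le e^KM(z)$. For the remaining annulus, let $J(\rho):=\int_0^{2\pi}M(\rho e^{i\vartheta})^p\,d\vartheta$. Since $d(r^2,r)\le1$, the values of $J$ on $[r^2,r]$ are comparable to $J(r)$. Therefore
$$
\int_{r<|z|<1}M_r^p\,\omega^\alpha\,dA\le C(1-r)^{\alpha+1}J(r)\le C\int_{r^2<|z|<r}M^p\omega^\alpha\,dA ,
$$
and (6.8) follows.

Apply Proposition 9 to $f_r$ and $M_r$ with $W=1$, and use (6.8) and (4.1). Letting $r\uparrow1$, we obtain (3.2) by Fatou's lemma.

By (3.2), $\delta_{p,\alpha}(\varepsilon)\ge c\,\varepsilon\,\tau^{2p}\,\Gamma$ for $\varepsilon>\varepsilon_*$. If $\varepsilon_*<0$, then $\tau=1$ and $\eta\ge|\varepsilon_*|$. If $\varepsilon_*=0$, then $\tau=1$ and $\eta=\varepsilon$. Together with Proposition 8, this proves (i), (iii) and (iv). ∎

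This also completes the proof of Theorem 2.

## 7. Generalized Young measures generated by holomorphic functions

From now on $p=1$ and $\alpha=0$, so that $c$ and $C$ are absolute constants. Propositions 6 and 9 give
$$
\int_{\mathbb D}|h|W\,dA\le\frac C{\varepsilon^2}\int_{h^{-1}(\Sigma_\varepsilon)}|h|W\,dA+\frac C\varepsilon W(0)|h(0)| \tag{7.1}
$$
whenever $h$ is holomorphic, $\log W$ is $c_0\varepsilon$-Lipschitz, and the left-hand side is finite.

**Theorem 11.** *Let $\Omega$ be a bounded Jordan domain of class $C^1$, and let a bounded sequence $(f_n)\subset A^1(\Omega)$ generate $(\nu,\lambda,\nu^\infty)$. Then:*

*(i) $f_n$ converges locally uniformly to some $f\in A^1(\Omega)$, $\nu_z$ is the Dirac mass at $f(z)$ for a.e. $z$, and $\lambda(\Omega)=0$;*

*(ii) for $\lambda$-a.e. $x\in\partial\Omega$,*
$$
\nu_x^\infty(I)\ge c|I|^2\qquad\text{for every arc }I\subset\mathbb T .
$$

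**Proof.** (i) By Montel's theorem and Fatou's lemma, every subsequence has a further subsequence converging locally uniformly to some $f\in A^1(\Omega)$. Testing (2.3) with compactly supported $g$ identifies $\nu_z$ and gives $\lambda(\Omega)=0$. In particular, $f$ does not depend on the subsequence.

(ii) Following [3], we first remove the interior part. Let $h_n:=f_n-f$. If $v$ is positively one-homogeneous and Lipschitz on $\mathbb C$, then $v(f_n)-v(h_n)-v(f)$ tends to zero pointwise and is dominated by a multiple of $|f|$. Thus (2.3) yields
$$
\int_\Omega g\,v(h_n)\,dA\to\int_{\partial\Omega}g(x)\langle\nu_x^\infty,v\rangle\,d\lambda(x)\qquad\text{for all }g\in C(\overline\Omega). \tag{7.2}
$$

Let $\Phi:\mathbb D\to\Omega$ be a conformal map. It extends to a homeomorphism of the closures. Since $\partial\Omega$ is of class $C^1$, Lindelöf's theorem [15, Theorem 3.2] says that a harmonic branch of $\arg\Phi'$ extends continuously to $\overline{\mathbb D}$. Its oscillation on $B_z$ therefore tends to zero as $|z|\to1$. By the interior gradient estimate, so does $\omega|\nabla\arg\Phi'|=\omega\big|\nabla\log|\Phi'|\big|$.

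Take a strictly positive $g\in C(\overline\Omega)$ with $g\circ\Phi\in C^1(\overline{\mathbb D})$, and put $U:=\log\big((g\circ\Phi)|\Phi'|^2\big)$. Then $\omega|\nabla U|\to0$ as $|z|\to1$. Define
$$
W:=e^{\psi_RU},\qquad\psi_R:=\min\{1,(d(0,\cdot)/R-1)_+\}.
$$
Almost everywhere,
$$
\omega|\nabla\log W|\le\sup_{d(0,\cdot)\ge R}\omega|\nabla U|+\frac1R\sup_{d(0,\cdot)\le2R}|U| ,
$$
and the right-hand side tends to zero as $R\to\infty$. Given $0<\varepsilon\le\pi/2$, we fix $R$ so that $\log W$ is $c_0\varepsilon$-Lipschitz.

Given $\vartheta\in\mathbb R$, choose a Lipschitz, positively one-homogeneous $v$ with
$$
|w|\chi_{\Sigma_\varepsilon}(e^{-i\vartheta}w)\le v(w)\le|w|\chi_{\Sigma_{2\varepsilon}}(e^{-i\vartheta}w).
$$
Apply (7.1) to $h=e^{-i\vartheta}h_n\circ\Phi$. The weight $W$ equals $(g\circ\Phi)|\Phi'|^2$ outside a compact set, and $h_n\to0$ locally uniformly. Changing variables, we get
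$$
\int_\Omega g|h_n|\,dA\le\frac C{\varepsilon^2}\int_\Omega g\,v(h_n)\,dA+o(1)\qquad\text{as }n\to\infty .
$$
By (7.2),
$$
\int_{\partial\Omega}g\,d\lambda\le\frac C{\varepsilon^2}\int_{\partial\Omega}g(x)\langle\nu_x^\infty,v\rangle\,d\lambda(x).
$$
This extends by uniform approximation to all continuous $g\ge0$. Hence
$$
\nu_x^\infty\big(\mathbb T\cap e^{i\vartheta}\Sigma_{2\varepsilon}\big)\ge\langle\nu_x^\infty,v\rangle\ge\varepsilon^2/C\qquad\text{for $\lambda$-a.e. }x .
$$
Discard the exceptional sets for all rational $\varepsilon$ and $\vartheta$. Every nondegenerate arc $I$ contains an arc $\mathbb T\cap e^{i\vartheta}\Sigma_{2\varepsilon}$ with rational parameters and $\varepsilon\ge|I|/8$. This proves (ii). ∎

**Remark 12.** The exponent $2$ in (ii) cannot be lowered. Let $\Omega=\mathbb D$ and $\varepsilon\le\pi/4$. Take $f_\beta$ from the proof of Proposition 8(c), and set $h_n(z):=nf_\beta(z^n)$. Then $h_n\to0$ locally uniformly. For continuous, positively one-homogeneous $v$, the substitution $\zeta=z^n$ gives
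$$
\int_{\mathbb D}v(h_n)\,dA=\int_{\mathbb D}v(f_\beta(\zeta))\,|\zeta|^{2/n-2}\,dA(\zeta)\to\int_{\mathbb D}v(f_\beta(\zeta))\,|\zeta|^{-2}\,dA(\zeta).
$$
For a triple generated by a subsequence, (5.1) and (5.2) therefore yield
$$
\lambda(\mathbb T)\ge c/\varepsilon,\qquad\int_{\mathbb T}\nu_x^\infty(\mathbb T\cap\Sigma_\varepsilon)\,d\lambda(x)\le C\varepsilon .
$$
Thus $\nu_x^\infty(\mathbb T\cap\Sigma_\varepsilon)\le C\varepsilon^2$ on a set of positive $\lambda$-measure.

## 8. Extremal quasiconformal mappings

Let $\Omega$ be a bounded Jordan domain, and let $\mu\in L^\infty(\Omega;\mathbb C)$ with $k:=\|\mu\|_\infty\in(0,1)$. The dilatation $\mu$ is *extremal* if a quasiconformal map of $\Omega$ onto $\mathbb D$ with this dilatation has the least maximal dilatation among all quasiconformal maps with the same boundary values. By the criterion of Hamilton, Krushkal, Reich and Strebel (see [7, 17]), this holds if and only if
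$$
\sup\Big\{\operatorname{Re}\int_\Omega\mu\phi\,dA:\ \phi\in A^1(\Omega),\ \|\phi\|_{L^1}=1\Big\}=k. \tag{8.1}
$$
We say that $\mu$ is of *Teichmüller type* if $\mu=k\bar\phi/|\phi|$ a.e. for some nonzero $\phi\in A^1(\Omega)$.

The connection between (8.1) and the angular distribution of mass is due to Ortel and Smith [13]. Theorem 11 gives the following local result, with no restriction on the angle.

**Theorem 13.** *Let $\Omega$ be a bounded Jordan domain of class $C^1$, and let $\mu$ be extremal but not of Teichmüller type. Then there is $x\in\partial\Omega$ such that, for every $w$ with $|w|=k$ and every $r>0$, the set*
$$
\{z\in\Omega\cap B(x,r):\ |\mu(z)-w|<r\}
$$
*has positive area. In particular, an extremal dilatation which omits a sector $e^{i\vartheta}\Sigma_\varepsilon$, however narrow, is of Teichmüller type.*

**Proof.** Let $(\phi_n)$ be a maximizing sequence in (8.1). Then
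$$
\int_\Omega\big(k|\phi_n|-\operatorname{Re}(\mu\phi_n)\big)\,dA\to0, \tag{8.2}
$$
and the integrands are nonnegative. Passing to a subsequence, we may assume that $(\phi_n)$ generates $(\nu,\lambda,\nu^\infty)$. Let $\phi$ be its locally uniform limit.

By Fatou's lemma, $k|\phi|=\operatorname{Re}(\mu\phi)$ a.e. If $\phi\not\equiv0$, this forces $\mu=k\bar\phi/|\phi|$, contrary to our assumption. Hence $\phi\equiv0$ and $\lambda(\partial\Omega)=1$. Let $x$ be any point of the support of $\lambda$.

Suppose that $|\mu-w|\ge r$ a.e. in $\Omega\cap B(x,r)$, for some $r>0$ and $|w|=k$. Let $I:=\{\xi\in\mathbb T:\ |k\bar\xi-w|<r/2\}$, a nonempty open subset of $\mathbb T$. For a.e. $z\in\Omega\cap B(x,r)$ and all $\xi\in I$,
$$
\frac{r^2}4\le|k\bar\xi-\mu(z)|^2\le2k\big(k-\operatorname{Re}(\mu(z)\xi)\big). \tag{8.3}
$$

Choose a continuous $g$ supported in $B(x,r)$, with $0\le g\le1$ and $g(x)=1$. Choose also a continuous, positively one-homogeneous $v$ with $0\le v\le|\cdot|$ and $\{v>0\}\cap\mathbb T=I$. By (8.2) and (8.3), $\int_\Omega g\,v(\phi_n)\,dA\to0$.

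By (2.3), however, this limit equals $\int_{\partial\Omega}g\,\langle\nu^\infty,v\rangle\,d\lambda$. This is positive by Theorem 11(ii) and the choice of $x$, a contradiction. ∎

**Example 14.** Theorems 11 and 13 fail for Lipschitz domains, as the familiar example of an angular region shows. Let $0<\gamma<1$ and $\Omega:=\mathbb D\cap\Sigma_{\gamma\pi/2}$. The functions $\phi_t(z):=t\,z^{t-2}/(\gamma\pi)$, $0<t<1$, have norm one and concentrate at $0$ as $t\downarrow0$. All of them take values in $\Sigma_{\gamma\pi}$.

Define $\mu(z):=kz^2/|z|^2$ for $|z|<\frac12$ and $\mu:=0$ elsewhere. Then $\int_\Omega\mu\phi_t\,dA\to k$, so $\mu$ is extremal. It omits a sector, and it is not of Teichmüller type because it vanishes on an open set.

## Appendix A. Proof of Lemma 1

We follow Domar's method [5]. We may assume $u(\zeta)=1$. Write $B:=B(\zeta,\rho)$, and for $j\ge0$ let $A_j$ be the area of $\{z\in B:\ 2^{j-1}<u(z)\le2^{j+1}\}$. We claim that
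$$
\rho\le\frac2{\sqrt\pi}\sum_{j\ge0}\sqrt{A_j}. \tag{A.1}
$$

Otherwise there are $r_j>0$ with $\pi r_j^2>4A_j$ and $\sum_jr_j<\rho$. Starting from $z_0:=\zeta$, we construct points with $u(z_j)\ge2^j$ and $|z_{j+1}-z_j|<r_j$. Once $z_0,\dots,z_j$ are chosen, the disc $B(z_j,r_j)$ lies in $B$. If $u\le2^{j+1}$ on this disc, the sub-mean value property gives
$$
2^j\le u(z_j)\le2^{j-1}+2^{j+1}\frac{A_j}{\pi r_j^2}<2^j ,
$$
which is impossible. So $z_{j+1}$ exists. It follows that $u$ is unbounded on $B$, contrary to its continuity on $\overline B$. This proves (A.1).

Each point belongs to at most two of the sets defining the $A_j$, and $2^{jq}\le2^qu^q$ on the $j$-th set. By (A.1) and the Cauchy–Schwarz inequality,
$$
\frac{\pi\rho^2}4\le\Big(\sum_{j\ge0}2^{-jq}\Big)\Big(\sum_{j\ge0}2^{jq}A_j\Big)\le\frac{2^{q+1}}{1-2^{-q}}\int_Bu^q\,dA .
$$
For $0<q\le2p$, the factor in front of the integral is at most $C/q$. ∎
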